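\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amscd,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\Spec}{Spec}

\title[Categorical resolutions in positive characteristic]{Categorical resolutions in positive characteristic, up to nilpotents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
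Using Hironaka's theorem, Kuznetsov--Lunts embedded the perfect complexes on any projective scheme of characteristic zero in a smooth and proper dg category. Over a perfect field of characteristic $p$, we show that the only obstruction to such a resolution is a $p$-power torsion class in K-theory. We deduce that all sufficiently large Frobenius thickenings of any projective scheme have smooth and proper categorical resolutions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Categorical resolutions}
Let $X$ be a projective scheme over a perfect field $k$. A \textit{categorical resolution} of $X$ is a smooth and proper dg category $T$ with functors
\[\pi^*:\Perf(X)\to T,\qquad \pi_*:T\to D^b(X)\]
such that $\pi^*$ is fully faithful and $\Hom(\pi^*E,t)\cong\Hom(E,\pi_*t)$ naturally. We call it \textit{geometric} if $T=D^b(Y)$ for a smooth projective scheme $Y$.

Kuznetsov--Lunts \cite{KL} constructed categorical resolutions in characteristic zero, for reduced and non-reduced schemes alike. They glue the derived categories of a resolution of singularities and of its centers. In characteristic $p$, resolution of singularities is known only up to dimension three \cite{CP}, and the existence of categorical resolutions is an open problem.

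\subsection{Resolutions of thickenings}
We solve this problem up to nilpotents, in every dimension and for arbitrary singularities. For a closed subscheme $X\subset P$ with ideal $I$, let $X^{[p^e]}\subset P$ be the subscheme defined by the $p^e$th powers of the sections of $I$.

\begin{thm}\label{thm1}
Let $X$ be a projective scheme over a perfect field $k$ of characteristic $p>0$, and let $X\subset P$ be an embedding in a smooth variety. For all sufficiently large $e$, the schemes
\[X^{[p^e]}\qquad\text{and}\qquad X\times\Spec k[\epsilon]/(\epsilon^{p^e})\]
have geometric categorical resolutions.
\end{thm}

We do not prove that $X$ itself always has a categorical resolution. The next theorem says exactly what is missing.

\subsection{The obstruction}
Recall that $D^b(X\times X)=D^b(X)\otimes D^b(X)$. Let $L(X)\subset G_0(X\times X)$ be the subgroup generated by the images of $K_0(S\otimes S')$, for all pairs of functors $S\to D^b(X)$ and $S'\to D^b(X)$ from smooth and proper categories. Define
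\[w(X):=[\OO_\Delta]\in G_0(X\times X)/L(X).\]
Let $G_0^{\mathrm{sm}}(X)\subset G_0(X)$ be the subgroup generated by pushforwards from smooth projective schemes.

\begin{thm}\label{thm2}
Let $X$ be a projective scheme over a perfect field.

(a) The scheme $X$ has a categorical resolution if and only if $w(X)=0$.

(b) If $[\OO_X]\in G_0^{\mathrm{sm}}(X)$, then $X$ has a geometric categorical resolution.

(c) In characteristic $p>0$, the class $w(X)$ is killed by a power of $p$.
\end{thm}

The thickenings in Theorem \ref{thm1} make the class of the structure sheaf divisible by a large power of $p$, and this kills the obstruction. Another consequence is that birational models can be replaced by alterations.

\begin{cor}\label{cor}
Let $X$ be as in Theorem \ref{thm1}. Assume that every integral closed subscheme of $X$ of dimension at least four has a smooth projective alteration of degree prime to $p$. Then $X$ has a geometric categorical resolution.
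\end{cor}

The main step in the proof of Theorem \ref{thm2} involves no alterations.

\begin{thm}\label{thm3}
Let $X$ be a quasi-projective scheme over a perfect field. There is a homological epimorphism $T\to D^b(X\times\Af^1)$ from a proper category $T$ with a full exceptional collection.
\end{thm}

We prove a stronger form of Theorem \ref{thm3} by Noetherian induction. Over a smooth affine open subset, it comes from a theorem of Efimov \cite{E3}. We extend over the complement by gluing in semi-orthogonal components supported on a thickened divisor. The factor $\Af^1$ kills the K-theoretic obstructions to these gluings. One more gluing then removes this factor when $w(X)=0$.

\subsection{Previous work on categorical resolutions}
Lunts \cite{L} proved that $D^b(X)$ is smooth over a perfect field. It is not proper when $X$ is singular. Efimov \cite{E1} showed that in characteristic zero $D^b(X)$ is a localization of a smooth and proper category, and he used homological epimorphisms for this purpose. He also showed that a general proper dg category need not embed in a smooth and proper one \cite{E2}.

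The class $w(X)$ is modeled on the finiteness obstruction of Wall \cite{W} and on its version for dg categories due to Efimov \cite{E3}. Multiplication by $\Af^1$ plays the role of Mather's multiplication by a circle \cite{Ma}. Gluing along a thickened center is an idea of Kuznetsov--Lunts. The abelian category in Subsection \ref{nonint} is a two-step form of their Auslander algebras, see \cite{KL}, \cite{BDG}. Unlike in \cite{KL}, our resolutions are not claimed to be linear over $X$.

\subsection{Structure of the paper}
Section \ref{s2} contains the formulas for gluing. In Section \ref{s3}, we introduce approximable categories and explain how to remove a factor $\Af^1$. We prove Theorem \ref{thm3} in Section \ref{s4}, and the remaining results in Section \ref{s5}.

\subsection{Notations and conventions}
The field $k$ is perfect and all schemes are quasi-projective over $k$. A \textit{category} is a small idempotent complete pretriangulated dg category over $k$. Functors, diagrams, colimits and Hom complexes are derived, and $\otimes$ is the idempotent completed tensor product.

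We write $D^b(X)$ for the bounded derived category of coherent sheaves, $\omega_X$ for the dualizing complex, and $\mathbb{D}$ for Grothendieck duality. By \cite[Section 6]{L}, we have $D^b(X)\otimes D^b(Y)\cong D^b(X\times Y)$ and the category $D^b(X)$ is smooth. Under $\mathbb{D}\otimes\id$, its diagonal bimodule corresponds to $\Delta_*\omega_X=\mathbb{D}\OO_\Delta$.

\section{Gluing and homological epimorphisms}\label{s2}

\subsection{Preliminaries}

\subsubsection{}\label{kernels}
We use the Morita theory of \cite{To}, \cite{TV}. A \textit{kernel} from $\A$ to $\B$ is a colimit preserving functor $\Ind\A\to\Ind\B$. Kernels form the category $\Ind(\A^\op\otimes\B)$, and those in $\A^\op\otimes\B$ are called \textit{perfect}. A category is smooth if its identity kernel is perfect.

A functor $\alpha$ extends to Ind-completions, where it has a colimit preserving right adjoint $\alpha^R$. For kernels $N$ and $N'$, we have
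\begin{equation}\label{mate}
(\alpha^\op\otimes\beta)(N)=\beta N\alpha^R,\qquad \Hom(N\alpha^R,N')=\Hom(N,N'\alpha).
\end{equation}
Let $S$ be smooth and proper. Then functors $S\to\A$ are the same as perfect kernels. Moreover, the perfect kernels from $\A$ to $S$ are exactly the kernels $\alpha^R$ for functors $\alpha:S\to\A$.

\subsubsection{}
The \textit{defect} of a functor $\pi:T\to\C$ is the kernel
\[Q(\pi):=\cone(\pi\pi^R\to\id_\C).\]
It is perfect if $T$ and $\C$ are smooth. The functor $\pi$ is a (homological) \textit{epimorphism} if $Q(\pi)=0$, that is, if $\pi^R$ is fully faithful. Epimorphisms are stable under composition.

\subsubsection{}\label{loc}
A functor $\lambda:\A\to\B$ is a \textit{localization} if it identifies $\B$ with the idempotent completion of $\A/\ker\lambda$. A localization is an epimorphism, and the objects of $\Ind\A$ which it kills form the category $\Ind(\ker\lambda)$, see \cite{N}. Localizations are stable under composition, and the sequence $\ker\lambda\to\A\to\B$ remains a localization sequence after tensoring with any category.

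Thomason \cite[Theorem 2.1]{Th} proved that an object belongs to a dense strictly full triangulated subcategory if and only if its class in $K_0$ comes from this subcategory. In particular, an object lifts along a localization if and only if its class does.

\subsubsection{}\label{line}
The diagonal of $\Af^1$ is the cone of an endomorphism of $\OO_{\Af^2}$. Hence, for any perfect kernel $N$ and any $m\geq1$, the kernel $N\otimes\id_{D^b(\Af^m)}$ has class zero in $K_0$.

\subsection{The defect of a glued functor}

\subsubsection{}
Let $M$ be a kernel from $\A_2$ to $\A_1$. The \textit{gluing} $\G=\A_1\times_M\A_2$ is generated by the images of fully faithful functors $\iota_j:\A_j\to\G$ with
\[\iota_2^R\iota_1=0,\qquad \iota_1^R\iota_2=M.\]
Every semi-orthogonal decomposition with two terms has this form. If $\A_1$ and $\A_2$ are smooth and proper and $M$ is perfect, then $\G$ is smooth and proper, see \cite[Section 4]{KL}. A functor $\gamma:\G\to\C$ is the same as a triple
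\[\alpha:\A_1\to\C,\qquad \beta:\A_2\to\C,\qquad \mu:\alpha M\to\beta.\]
By adjunction, giving $\mu$ is equivalent to giving a map $M\beta^R\to\alpha^R$.

\begin{prop}\label{square}
(a) The cone of the natural map $\iota_2\beta^R\to\gamma^R$ is $\iota_1\cone(M\beta^R\to\alpha^R)$.

(b) The functor $\gamma$ is an epimorphism if and only if the square
\begin{equation}\label{sq}
\begin{CD}
\alpha M\beta^R @>{\mu}>> \beta\beta^R\\
@VVV @VVV\\
\alpha\alpha^R @>>> \id_\C
\end{CD}
\end{equation}
is a pushout. Equivalently, the induced map $\cone(\mu)\beta^R\to Q(\alpha)$ is an isomorphism.
\end{prop}

\begin{proof}
For $\gamma=\id_\G$, the total cone of \eqref{sq} is $Q(\iota_1)Q(\iota_2)$. This vanishes because $Q(\iota_2)$ takes values in $\Ind\A_1$. Composing this pushout square with $\gamma^R$ on the right gives (a). Composing further with $\gamma$ on the left shows that $\gamma\gamma^R$ is the pushout of $\alpha\alpha^R\leftarrow\alpha M\beta^R\to\beta\beta^R$, which gives (b).
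\end{proof}

\begin{cor}\label{epiglue}
Let $\tau_j:\A_j'\to\A_j$ be epimorphisms and assume that $M=\tau_1M'\tau_2^R$. Then the induced functor $\A_1'\times_{M'}\A_2'\to\A_1\times_M\A_2$ is an epimorphism.
\end{cor}

\begin{proof}
The counits $\tau_j\tau_j^R\cong\id$ identify its square \eqref{sq} with the square for $\id_\G$.
\end{proof}

\subsection{Liftable objects}

\subsubsection{}\label{models}
Fix one of the following classes of smooth and proper categories, and call its members \textit{models}:
\begin{enumerate}
\item[(i)] all smooth and proper categories,
\item[(ii)] those with a semi-orthogonal decomposition into derived categories of smooth projective schemes,
\item[(iii)] those with a full exceptional collection.
\end{enumerate}
Each class contains $D^b(\PP^N)$. Each is closed under opposites, tensor products and gluing along perfect kernels, in particular under finite products. The arguments up to the end of Section \ref{s4} apply to all three.

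\subsubsection{}\label{liftmor}
We explain how to lift morphisms. Let $\sigma_j:S_j\to\C$, for $j=1,2$, be functors from models. Choose a presentation
\begin{equation}\label{pres}
\sigma_1^R\sigma_2=\colim_\lambda M_\lambda
\end{equation}
as a filtered colimit of perfect kernels. For every $\lambda$, we obtain a model $S_\lambda:=S_1\times_{M_\lambda}S_2$ with a functor to $\C$ extending $\sigma_1$ and $\sigma_2$. Let $\mathcal{E}$ be any category and let $N_j\in\mathcal{E}\otimes S_j$. Since $N_1$ is compact,
\[\colim_\lambda\Hom_{\mathcal{E}\otimes S_\lambda}(\iota_1N_1,\iota_2N_2)=\colim_\lambda\Hom(N_1,M_\lambda N_2)=\Hom_{\mathcal{E}\otimes\C}(\sigma_1N_1,\sigma_2N_2).\]
Thus every morphism $\sigma_1N_1\to\sigma_2N_2$ lifts to $\mathcal{E}\otimes S_\lambda$ for large $\lambda$.

\subsubsection{}\label{liftable}
An object of $\A\otimes\B$ is \textit{liftable} if it is the image of an object of $S\otimes S'$, for some functors $S\to\A$ and $S'\to\B$ from models. By Subsection \ref{kernels}, a perfect kernel is liftable if and only if it has the form $\beta\alpha^R$, for two functors $\alpha$ and $\beta$ defined on one model.

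Consider a morphism between two objects with given lifts. Apply Subsection \ref{liftmor} to the factor $\B$ and then to the factor $\A$. After enlarging the models in this way, the morphism comes from a morphism between the given lifts. Hence the liftable objects form a triangulated subcategory. It contains all objects $a\otimes b$, so it is dense. Thomason's theorem gives:

\begin{prop}\label{thom}
An object of $\A\otimes\B$ is liftable if and only if its class in $K_0$ is an integral combination of classes of liftable objects. In particular, objects of class zero are liftable.
\end{prop}

\section{Approximable categories}\label{s3}

A category $\C$ is \textit{approximable} if every functor $\rho:S\to\C$ from a model factors through an epimorphism $T\to\C$ from a model. By taking products, finitely many such functors then factor through one epimorphism.

\subsection{Localization and gluing}

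\begin{prop}\label{zero}
It suffices to check the above condition for functors $\rho$ of class zero in $K_0(S^\op\otimes\C)$.
\end{prop}

\begin{proof}
Let $\rho:S\to\C$ be arbitrary and let $S':=S\otimes D^b(\PP^1)$. For $a\in\{0,\infty\}$, let $\rho_a:=\rho\otimes i_a^*:S'\to\C$, where $i_a^*$ is the fiber at $a$. The functor $\rho_0\oplus\rho_\infty[1]$ has class zero. We can thus write it as $\pi M$, for an epimorphism $\pi:T\to\C$ from a model and a functor $M:S'\to T$.

Let $\mu:\pi M\to\rho_0$ be the projection. Then
\[\cone(\mu)\rho_0^R=\rho\rho^R\otimes i_\infty^*i_{0*}[2]=0=Q(\pi).\]
By Proposition \ref{square}, the triple $(\pi,\rho_0,\mu)$ is an epimorphism $T\times_MS'\to\C$. The functor $\rho=\rho_0(-\otimes\OO_{\PP^1})$ factors through it.
\end{proof}

\begin{cor}\label{apploc}
If $\G$ is approximable and $\G\to\C$ is a localization, then $\C$ is approximable.
\end{cor}

\begin{proof}
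A functor $S\to\C$ of class zero lifts to $\G$ by Subsection \ref{loc}.
\end{proof}

\begin{prop}\label{appglue}
If $\A_1$ and $\A_2$ are approximable and $M$ is a liftable perfect kernel, then $\G=\A_1\times_M\A_2$ is approximable.
\end{prop}

\begin{proof}
A functor $\rho:S\to\G$ is the cone of a map $\iota_1\rho_1\to\iota_2\rho_2$, for functors $\rho_j:S\to\A_j$. By \eqref{mate}, this map corresponds to a morphism of liftable kernels $u:\rho_1\rho_2^R\to M$. The source of $u$ has the lift $\id_S$.

By Subsection \ref{liftable}, there are functors $\tau_j:T_j\to\A_j$ from models, factorizations $\rho_j=\tau_j\rho_j'$, and a morphism $u':\rho_1'\rho_2'^R\to M'$ in $T_2^\op\otimes T_1$ with image $u$. Since the $\A_j$ are approximable, we may assume that the $\tau_j$ are epimorphisms. Then $T_1\times_{M'}T_2\to\G$ is an epimorphism by Corollary \ref{epiglue}, and $u'$ defines a lift of $\rho$.
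\end{proof}

\subsection{Removing an affine line}

\begin{prop}\label{wall}
Let $\C$ be a smooth category such that $\id_\C$ is liftable and $\C\otimes D^b(\Af^1)$ is approximable. Then $\C$ is approximable.
\end{prop}

\begin{proof}
Choose functors $\beta,\nu:S\to\C$ from a model and an isomorphism $\nu\beta^R\cong\id_\C$. By \eqref{mate}, it corresponds to a map $\theta:\nu\to\beta$. Let $x$ be the coordinate on $\Af^1$ and define
\[N:=\cone\big(\theta\otimes x:\nu\otimes k[x]\to\beta\otimes k[x]\big):S\to\C\otimes D^b(\Af^1).\]
Let $\rho$ be a functor from a model to $\C$. Choose an epimorphism $\pi:T\to\C\otimes D^b(\Af^1)$ from a model through which both $N$ and $\rho\otimes k[x]$ factor, and write $N=\pi M$.

Let $r:\C\otimes D^b(\Af^1)\to\C$ be the restriction to $x=0$ and let $\alpha:=r\pi$. Then $\rho$ factors through $\alpha$. The functor $r^R$ is the cone of $x$ acting on $-\otimes k[x]$. Therefore
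\[\alpha\alpha^R=rr^R=\id_\C\oplus\id_\C[1],\qquad Q(\alpha)=\id_\C[2].\]
The pair $(\theta,\id_\beta)$ induces a map of cones $N\to r^R\beta$. Let $\mu:\alpha M=rN\to\beta$ be its adjoint. Explicitly, $\mu$ is the composition
\[\beta\oplus\nu[1]\xrightarrow{\id\oplus\theta[1]}\beta\oplus\beta[1]=\alpha\alpha^R\beta\to\beta,\]
where the last map is the projection. Thus $\cone(\mu)=\nu[2]$, and the map $\cone(\mu)\beta^R\to Q(\alpha)$ is the shift by two of
\[\nu\beta^R\xrightarrow{\theta}\beta\beta^R\to\id_\C.\]
This is the chosen isomorphism. By Proposition \ref{square}, the triple $(\alpha,\beta,\mu)$ is an epimorphism $T\times_MS\to\C$, and $\rho$ factors through it.
\end{proof}

\section{Coherent sheaves on $X\times\Af^m$}\label{s4}

Theorem \ref{thm3} follows from the next statement for the class (iii) of models.

\begin{thm}\label{main}
For every scheme $X$ and every $m\geq1$, the category $D^b(X\times\Af^m)$ is approximable.
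\end{thm}

\subsection{Non-integral schemes}\label{nonint}

\begin{prop}\label{aus}
Let $X_1,X_2\subset X$ be closed subschemes whose ideals satisfy $I_1I_2=0$. There are a perfect kernel $M$ and a localization
\[D^b(X_1)\times_MD^b(X_2)\to D^b(X).\]
\end{prop}

\begin{proof}
Note that $I_1$ is a sheaf on $X_2$. Let $\mathsf{A}$ be the abelian category of pairs $(E,F)$ of coherent sheaves on $X$ and $X_2$, with maps
\[a:F\to E,\qquad b:I_1\otimes E\to F\]
such that $ab$ and $b(1\otimes a)$ are the multiplication maps. Tensor products are underived in this definition. The exact functor $(E,F)\mapsto E$ has the fully faithful right adjoint $E\mapsto(E,\sHom(\OO_{X_2},E))$, so it is a Serre quotient. By \cite[Theorem 3.2]{Mi}, the functor $D^b(\mathsf{A})\to D^b(X)$ is a localization.

For sheaves $E$ on $X_1$ and $F$ on $X_2$, define $\iota_1E:=(E,0)$ and $\iota_2F:=(F,F)$, with $a=\id$ in the second case. The exact functor $\iota_2$ has the exact right adjoint $(E,F)\mapsto F$. Hence $\iota_2$ is fully faithful on derived categories and $\iota_2^R\iota_1=0$. The kernel and cokernel of $\iota_2F\to(E,F)$ lie in the image of $\iota_1$, so the two images generate $D^b(\mathsf{A})$.

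The right adjoint of $\iota_1$ on abelian categories is $\ker(E\to\sHom(I_1,F))$. We derive it in the quasi-coherent version of $\mathsf{A}$. There, every object embeds in a sum of injective objects
\[(E,\sHom(\OO_{X_2},E))\quad\text{and}\quad(\sHom(I_1,F),F),\]
with $E$ injective on $X$ and $F$ injective on $X_2$. For an object $(E',F')$ of either type, the sheaf $F'$ is injective on $X_2$ and the map $E'\to\sHom(I_1,F')$ is surjective. Thus $\iota_1^R(E,F)$ is a bounded below complex on $X_1$ whose pushforward to $X$ is
\begin{equation}\label{adj}
\cone\big(E\to R\sHom_{X_2}(I_1,F)\big)[-1].
\end{equation}
Taking $F=0$ shows that $\iota_1$ is fully faithful. So $D^b(\mathsf{A})$ is the gluing along $M=\iota_1^R\iota_2$.

It remains to see that $M$ is perfect. By \eqref{adj} and the K\"unneth formula, the same construction for the subschemes $X_2\times X_j\subset X_2\times X$ gives the kernel $\id\otimes M$. The object of $\Ind D^b(X_2\times X_1)$ corresponding to $M$ is $(\id\otimes M)(\Delta_*\omega_{X_2})$. By \eqref{adj}, this is a bounded below complex whose pushforward to $X_2\times X$ is
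\[\Delta_*\cone\big(\omega_{X_2}\to R\sHom_{X_2}(I_1,\omega_{X_2})\big)[-1].\]
It is bounded and coherent by Grothendieck duality.
\end{proof}

\subsection{Smooth affine schemes}
A category is \textit{homotopically finitely presented} if, up to Morita equivalence, it is a retract of a semi-free dg algebra with finitely many generators. We use the following part of the main theorem of Efimov \cite{E3}.

\begin{thm}\label{efimov}
Let $\C$ be a homotopically finitely presented category over a field. Assume that $[\id_\C]$ is in the image of $K_0(\C^\op)\otimes K_0(\C)\to K_0(\C^\op\otimes\C)$. Then there is a localization $T_0\to\C$, where $T_0$ is a proper category with a full exceptional collection.
\end{thm}

\begin{cor}\label{generic}
Let $U\subset X$ be a smooth affine open subscheme. There are a model $T_0$ and a functor $\pi_0:T_0\to D^b(X\times\Af^1)$ whose restriction to $U\times\Af^1$ is a localization.
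\end{cor}

\begin{proof}
We recall why $A=\OO(U\times\Af^1)$ is homotopically finitely presented. For every $n\geq1$, there is a connective semi-free dg algebra $B$ with finitely many generators such that $H_0(B)=A$ and $H_i(B)=0$ for $0<i<n$. For $n=1$, take a finite presentation of $A$. Given $B$ for some $n$, the bimodule $H_n(B)$ is the lowest homology of the perfect complex of bimodules $\cone(A\otimes^L_BA\to A)$. It is thus finitely generated, and finitely many new generators kill it. The obstructions to a section of $B\to A$ lie in the groups $HH^{i+2}(A,H_i(B))$ with $i\geq n$. They vanish for large $n$ because $A$ is smooth.

By Subsection \ref{line} and Theorem \ref{efimov}, there is a localization $T_0\to D^b(U\times\Af^1)$. The map $G_0(X\times\Af^1)\to G_0(U\times\Af^1)$ is surjective, and $K_0(T_0^\op\otimes-)$ is a finite sum of copies of $K_0(-)$. Hence this functor lifts to $D^b(X\times\Af^1)$ by Subsection \ref{loc}.
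\end{proof}

\subsection{Extension over a divisor}\label{int}

\subsubsection{}
Let $X$ be integral. Since $k$ is perfect, we can choose a locally closed embedding $X\subset\PP^N$ and a hyperplane $H$ such that $U:=X\setminus H$ is non-empty, smooth and affine. Fix $m\geq N+2$. Let
\[\C:=D^b(X\times\Af^m),\qquad D:=(X\cap H)\times\Af^m.\]
Then $D$ is an effective Cartier divisor. The restriction $q:\C\to D^b(U\times\Af^m)$ is a localization. We denote its kernel by $\C_D$. We have
\begin{equation}\label{colims}
q^Rq=\colim_n\big(-\otimes\OO(nD)\big),\qquad \C_D=\colim_nD^b(nD).
\end{equation}
The second formula holds because, by the Artin--Rees lemma, $\C_D$ is the derived category of the abelian category of coherent sheaves supported on $D$.

\subsubsection{}
We first confine the defect to $D$ in both variables.

\begin{prop}\label{step1}
There are a model $T$ with an autoequivalence $t\mapsto t(1)$ and a functor $\pi:T\to\C$ such that:

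(a) $q\pi$ is a localization,

(b) $\pi(t(1))\cong\pi(t)\otimes\OO(D)$ naturally in $t$,

(c) $Q(\pi)\cong\beta\alpha^R$ for functors $\alpha,\beta:S'\to\C_D\subset\C$ from a model.
\end{prop}

\begin{proof}
The group $\Af^N$ acts on $\PP^N$ by translations of $\PP^N\setminus H$. Define
\[W:=X\times\Af^1\times\Af^N,\qquad h:W\to\PP^N,\quad h(x,s,v):=v\cdot x.\]
Then $h^{-1}(H)=(X\cap H)\times\Af^{N+1}$. Let $q'$ be the restriction to the complement of this divisor and let $\mathrm{pr}:W\to X\times\Af^1$ be the projection. With $\pi_0$ as in Corollary \ref{generic}, consider
\[\pi':T_0\otimes D^b(\PP^N)\to D^b(W),\qquad t\otimes E\mapsto\mathrm{pr}^*\pi_0(t)\otimes h^*E.\]
The map $(\mathrm{pr},h)$ is an open immersion of $U\times\Af^{N+1}$ in $U\times\Af^1\times\PP^N$. Thus $q'\pi'$ is a localization, and so $q'Q(\pi')q'^R=0$.

The functor $\pi'$ is linear over $\Perf(\PP^N)$, and hence so are $\pi'^R$ and $Q(\pi')$. It follows that $Q(\pi')$ commutes with $q'^Rq'=\colim_n(-\otimes h^*\OO(nH))$. Therefore
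\[q'Q(\pi')=0,\qquad Q(\pi')q'^R=0.\]
By Subsection \ref{loc}, the perfect kernel $Q(\pi')$ lies in $(\ker q')^\op\otimes\ker q'$.

Let $l:=m-N-1\geq1$ and let $\pi$ be the tensor product of $\pi'$ with the restriction $D^b(\PP^l)\to D^b(\Af^l)$. Then (a) holds, and (b) holds for the twist by $\OO_{\PP^N}(1)$. The kernel $Q(\pi)=Q(\pi')\otimes\id_{D^b(\Af^l)}$ has class zero in $K_0(\C_D^\op\otimes\C_D)$ by Subsection \ref{line}. So (c) follows from Proposition \ref{thom}.
\end{proof}

\subsubsection{}
Next we construct a section which agrees with the right adjoint away from $D$.

\begin{prop}\label{step2}
Let $\rho:S\to\C$ be a functor of class zero from a model. Then $\rho$ factors through a functor $\pi_1:T_1\to\C$ from a model with the following property. There are a perfect kernel $J$ and a map $\eta:J\to\pi_1^R$ such that:

(a) the adjoint map $\pi_1J\to\id_\C$ is an isomorphism,

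(b) $\cone(\eta)q^R=0$.
\end{prop}

\begin{proof}
We use the notation of Proposition \ref{step1}. The functor $q\rho$ has class zero and $q\pi$ is a localization, so $q\rho\cong q\pi g$ for a functor $g:S\to T$. By \eqref{colims}, the adjoint map $\pi g\to q^Rq\rho$ factors through some $\rho\otimes\OO(nD)$. After replacing $g$ by $g(-n)$, we obtain a map $\pi g\to\rho$ which becomes an isomorphism under $q$. We thus have triangles
\begin{equation}\label{triangles}
\zeta\to\pi g\to\rho,\qquad \beta\alpha^R[-1]\to\pi\pi^R\to\id_\C,
\end{equation}
where $\zeta$ is a functor $S\to\C_D$.

Let $\sigma:=(\zeta,\beta):S\times S'\to\C$. We have $q\sigma=0$, so $\sigma^Rq^R=0$. Similarly $\alpha^Rq^R=0$, so $Q(\pi)q^R=0$. It follows that
\[(\sigma^R\pi)(q\pi)^R=\sigma^R\pi\pi^Rq^R\cong\sigma^Rq^R=0.\]
Apply Subsection \ref{loc} to the localization $(q\pi)^\op\otimes\id$. It shows that $\sigma^R\pi$ is a filtered colimit of perfect kernels $M_\lambda$ with $M_\lambda\pi^Rq^R=0$. Use this presentation in \eqref{pres}, and let
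\[\pi_1:T_1:=(S\times S')\times_{M_\lambda}T\to\C\]
be the resulting functor. For large $\lambda$, the first maps of both triangles \eqref{triangles} lift to $T_1$. The cone of the first lift is a lift of $\rho$. The cone of the second lift is a perfect kernel
\[J:=\cone\big(\iota_1\alpha^R[-1]\to\iota_2\pi^R\big),\]
with an isomorphism $\pi_1J\cong\id_\C$ which extends the counit $\pi\pi^R\to\id_\C$. Let $\eta$ be the adjoint of this isomorphism, so that (a) holds.

The composition $\iota_2\pi^R\to J\to\pi_1^R$ is adjoint to the counit, so it is the map in Proposition \ref{square}(a). Its cone is $\iota_1\cone(M_\lambda\pi^R\to\sigma^R)$, and the cone of its first factor is $\iota_1\alpha^R$. Both vanish after composition with $q^R$. This proves (b).
\end{proof}

\subsubsection{}
Finally, we kill the defect by gluing in a thickening of $D$.

\begin{prop}\label{step3}
If $D^b(nD)$ is approximable for all $n\geq1$, then $\C$ is approximable.
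\end{prop}

\begin{proof}
By Proposition \ref{zero}, it suffices to factor the functor $\pi_1$ of Proposition \ref{step2} through an epimorphism from a model.

The perfect kernel $\cone(\eta)$ lies in $\C_D^\op\otimes T_1$. By \eqref{colims}, there is an inclusion $i:nD\to X\times\Af^m$ such that
\[\cone(\eta)\cong Zi^!,\]
where $i^!:=(i_*)^R$ and $Z$ is a perfect kernel from $D^b(nD)$ to $T_1$. By \eqref{mate}, the connecting map $Zi^![-1]\to J$ corresponds to a map $z:Z[-1]\to Ji_*$, and it factors as
\[Zi^![-1]\xrightarrow{z}Ji_*i^!\to J.\]
Since $nD$ is Cartier, $i^*$ preserves bounded complexes. Hence $Ji_*=J(i^*)^R$ is perfect, and so is $M:=\cone(z)$.

Taking cones in the above factorization, we see that $\pi_1^R$ is the pushout of $J\leftarrow Ji_*i^!\to Mi^!$. In particular, we obtain a map $Mi^!\to\pi_1^R$. Let $\mu:\pi_1M\to i_*$ be the corresponding map, and consider the diagram
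\[
\begin{CD}
\pi_1Ji_*i^! @>>> \pi_1Mi^! @>{\mu}>> i_*i^!\\
@VVV @VVV @VVV\\
\pi_1J @>{\eta}>> \pi_1\pi_1^R @>>> \id_\C.
\end{CD}
\]
The left square is a pushout. Both horizontal compositions are induced by the isomorphism $\pi_1J\to\id_\C$, so the outer rectangle is a pushout. Hence the right square is a pushout. By Proposition \ref{square}, the triple $(\pi_1,i_*,\mu)$ is an epimorphism
\[T_1\times_MD^b(nD)\to\C.\]
The kernel $M$ is liftable by Subsection \ref{kernels}, because $T_1$ is a model. The source of this epimorphism is thus approximable by Proposition \ref{appglue}. Applying this to the inclusion of $T_1$ gives the required factorization of $\pi_1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We may assume that $X$ is non-empty. By Noetherian induction, we may also assume that the statement holds for all $m\geq1$ and all closed subschemes of $X$ other than $X$.

Suppose that $X$ is not integral. Then there are non-zero ideals $I_1$ and $I_2$ with $I_1I_2=0$. Tensor the localization of Proposition \ref{aus} with $D^b(\Af^m)$. The gluing kernel acquires class zero by Subsection \ref{line}, so it is liftable. The statement follows from Proposition \ref{appglue} and Corollary \ref{apploc}.

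Suppose that $X$ is integral. In the notation of Subsection \ref{int}, we have $nD=n(X\cap H)\times\Af^m$. Proposition \ref{step3} thus gives the statement for $m\geq N+2$. For every $m\geq1$, the identity kernel of $D^b(X\times\Af^m)$ has class zero. Proposition \ref{wall} and descending induction give the statement for all $m\geq1$. \qed

\section{Resolutions of projective schemes}\label{s5}

In this Section, $X$ is projective.

\subsection{Resolutions and the diagonal}

\begin{prop}\label{suff}
If $\OO_\Delta\in D^b(X)\otimes D^b(X)$ is liftable, then some model is a categorical resolution of $X$.
\end{prop}

\begin{proof}
Duality on $X\times X$ is $\mathbb{D}\otimes\mathbb{D}$, and models are closed under opposites. So the identity kernel of $D^b(X)$ is liftable. By Theorem \ref{main} and Proposition \ref{wall}, there is an epimorphism $\pi:T\to D^b(X)$ from a model.

For $E\in\Perf(X)$ and $t\in T$, Serre duality gives
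\[\Hom\big(t,\pi^R(E\otimes\omega_X)\big)=\Hom(\pi t,E\otimes\omega_X)=\Hom(E,\pi t)^*.\]
This complex has finite total dimension. As $T$ is smooth, it follows that $\pi^R(E\otimes\omega_X)$ lies in $T$. Let $\Sigma$ be the Serre functor of $T$, and define
\[\pi^*E:=\Sigma^{-1}\pi^R(E\otimes\omega_X),\qquad\pi_*:=\pi.\]
Then $\Hom(\pi^*E,t)=\Hom(E,\pi_*t)$. The functor $\pi^R$ is fully faithful because $\pi$ is an epimorphism. The functor $-\otimes\omega_X$ is fully faithful on $\Perf(X)$ because $R\sHom(\omega_X,\omega_X)=\OO_X$. Hence $\pi^*$ is fully faithful.
\end{proof}

\begin{prop}\label{nec}
If $X$ has a categorical resolution, then $w(X)=0$.
\end{prop}

\begin{proof}
Let $(T,\pi^*,\pi_*)$ be a categorical resolution, and let $\pi':=\mathbb{D}\pi_*\Sigma:T^\op\to D^b(X)$. Serre duality on $X$ and on $T$ gives $\Hom(E^\vee,\pi't)=\Hom(t,\pi^*E)$ for $E\in\Perf(X)$. Let
\[K:=(\pi'\otimes\pi_*)(\id_T)\in D^b(X\times X).\]
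For $E,F\in\Perf(X)$, we obtain natural isomorphisms
\[\Hom(E^\vee\boxtimes F,K)=\Hom(\pi^*F,\pi^*E)=\Hom(F,E)=\Hom(E^\vee\boxtimes F,\OO_\Delta).\]
Complexes of quasi-coherent sheaves on $X\times X$ are the same as bimodules over $\Perf(X)$. Thus $K\cong\OO_\Delta$, and so $[\OO_\Delta]\in L(X)$.
\end{proof}

\subsection{Alterations}

\subsubsection{}\label{push}
Let $f:Y\to X$ be a morphism from a smooth projective scheme and let $E\in D^b(Y)$. Then $\Delta_*f_*E=(f_*\otimes f_*)(\Delta_*E)$ is liftable for the classes (i) and (ii) of Subsection \ref{models}. So $\Delta_*$ sends $G_0^{\mathrm{sm}}(X)$ to the subgroup generated by liftable objects.

\subsubsection{}
Gabber's refinement \cite[Theorem 2.1]{IT} of de Jong's theorem \cite{dJ} gives the following. Let $Z$ be an integral projective scheme over $k$ and let $\ell$ be a prime invertible in $k$. Then there is an alteration $f:Y\to Z$ of degree prime to $\ell$, with $Y$ smooth and projective.

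\begin{prop}\label{torsion}
If $k$ has characteristic $p>0$, then every element of $G_0(X)/G_0^{\mathrm{sm}}(X)$ is killed by a power of $p$.
\end{prop}

\begin{proof}
The group $G_0(X)$ is generated by the classes $[\OO_Z]$ of integral closed subschemes. For an alteration $f:Y\to Z$, the class $f_*[\OO_Y]-\deg(f)[\OO_Z]$ is supported in dimension less than $\dim Z$. By induction on dimension, the quotient vanishes after tensoring with $\mathbb{Z}_{(\ell)}$, for every prime $\ell\neq p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Part (a) follows from Propositions \ref{thom}, \ref{suff} and \ref{nec}, for the class (i) of models.

For part (b), use the class (ii). By Subsection \ref{push} and Proposition \ref{thom}, the sheaf $\OO_\Delta$ is liftable. So some model $T$ is a categorical resolution of $X$. Orlov \cite[Theorem 4.15]{O} proved that a proper category with a semi-orthogonal decomposition into derived categories of smooth projective schemes is an admissible subcategory of $D^b(Y)$, for a smooth projective scheme $Y$. Compose $\pi^*$ with the inclusion $T\subset D^b(Y)$, and compose $\pi_*$ with its right adjoint. The result is a geometric categorical resolution.

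Part (c) follows from Subsection \ref{push} and Proposition \ref{torsion}. \qed

\subsection{Proof of Theorem \ref{thm1}}
For a nilpotent thickening $X\subset X'$, d\'evissage identifies $G_0(X)$ with $G_0(X')$, and it sends $G_0^{\mathrm{sm}}(X)$ into $G_0^{\mathrm{sm}}(X')$. By Theorem \ref{thm2}(b), it suffices to check that $[\OO_{X'}]\in G_0^{\mathrm{sm}}(X)$.

For $X'=X\times\Spec k[\epsilon]/(\epsilon^{p^e})$, this class is $p^e[\OO_X]$, and Proposition \ref{torsion} applies.

Now let $X'=X^{[p^e]}$. If $X=P$, there is nothing to prove, so assume that $X$ has positive codimension. The absolute Frobenius morphism of $P$ is flat and preserves supports. Pullback along it defines an endomorphism $\varphi$ of the Grothendieck group of sheaves on $P$ supported on $X$, which is $G_0(X)$. We have $[\OO_{X'}]=\varphi^e[\OO_X]$.

Let $Z\subset X$ be an integral closed subscheme of codimension $c$ in $P$. Then $Z^{[p]}$ has length $p^c$ at its generic point, so $(\varphi-p^c)[\OO_Z]$ is supported in codimension greater than $c$. Therefore
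\[\prod_{c=1}^{d}(\varphi-p^c)=0\quad\text{on }G_0(X),\qquad d:=\dim P.\]
Let $\Gamma\subset G_0(X)$ be the subgroup generated by the classes $\varphi^e[\OO_X]$ for $e\geq0$. The above relation shows that $\Gamma$ is finitely generated and that $\varphi^d\Gamma\subset p\Gamma$. By Proposition \ref{torsion}, we have $p^a\Gamma\subset G_0^{\mathrm{sm}}(X)$ for some $a$. Hence $\varphi^e[\OO_X]\in G_0^{\mathrm{sm}}(X)$ for all $e\geq ad$. \qed

\subsection{Proof of Corollary \ref{cor}}
Integral projective schemes of dimension at most three over $k$ have projective resolutions of singularities \cite{CP}. Together with the hypothesis, this shows that the proof of Proposition \ref{torsion} also applies to $\ell=p$. Thus $G_0^{\mathrm{sm}}(X)=G_0(X)$, and we conclude by Theorem \ref{thm2}(b). \qed

\end{document}
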